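\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\val{val}
\renewcommand{\phi}{\varphi}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bbf}{\mathbb{B}}
\newcommand{\Ubb}{\mathbb{U}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xfrak}{\mathfrak{X}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{Irreducible components of finite slope spaces}
\author{Claude}
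\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the space of trianguline deformations of a mod $p$ representation of the Galois group of a $p$-adic field has finitely many irreducible components. The prime, the field, the dimension and the residual representation are arbitrary. This answers a question of Hellmann on local finite slope spaces.
\end{abstract}
\maketitle

\section{Introduction}

Finite slope spaces, which go back to Kisin \cite{Ki1}, are the Galois theoretic counterparts of eigenvarieties. Given a residual pseudo-character $\bar\tau$ of $\Gcal_{\Q_p}$ of dimension $d<p$, Hellmann \cite{He} constructs a smooth space $\Scal^{\rm ns}(\bar\tau)$ of trianguline representations with reduction $\bar\tau$. It maps to the space of pairs consisting of a pseudo-character and a parameter, and the local finite slope space $X(\bar\tau)$ is the closure of the image. These spaces are not quasi-compact, and Hellmann asks in \cite[3.2]{He} whether $X(\bar\tau)$ has finitely many connected components. This is the local analogue of a question of Coleman and Mazur \cite{CM} on the eigencurve.

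The closest earlier results concern $\GL_2(\Q_p)$. Liu, Truong, Xiao and Zhao \cite{LTXZ} prove the ghost conjecture of Bergdall and Pollack \cite{BP} for $p\geq 11$ and residual representations that are reducible and very generic at $p$. They deduce that the corresponding spectral curves have finitely many irreducible components. Wang \cite{Wa} treats further cases that are not generic.

Our results are the following. Let $K$ be a finite extension of $\Q_p$ and let $\bar\rho:\Gcal_K\to\GL_d(\mathbb F)$ be a continuous representation over a finite field of characteristic $p$. Let $X_{\rm tri}(\bar\rho)$ be the trianguline variety of Breuil, Hellmann and Schraen \cite{BHS}, which is the framed version of the finite slope space.

\begin{theo}\label{main}
For all $p$, $K$, $d$ and $\bar\rho$, the space $X_{\rm tri}(\bar\rho)$ has only finitely many irreducible components.
\end{theo}

\begin{cor}\label{question}
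For every $\bar\tau$, the space $\Scal^{\rm ns}(\bar\tau)$ has finitely many connected components, and $X(\bar\tau)$ has finitely many irreducible components.
\end{cor}

\begin{rem}
(i) By \cite[Th\'eor\`eme 1.1]{BHS}, the patched eigenvariety of that paper also has finitely many irreducible components.\\
(ii) We do not determine the number of components.
\end{rem}

We show that every component $Z$ contains a point of bounded slope over a fixed affinoid. Suppose that the least slope $S$ on $Z$ is large. Near an integral weight, a trianguline representation is described by a triangular differential equation on an annulus, with singular points at the conjugates of a uniformizer of $K$. We choose the weight so that the growth exponents of the solutions are well separated but small compared with $S$. As $S$ is minimal, these exponents never occur on $Z$ in a different order. The maximum principle then forces the monodromy around the outer end of the annulus to be almost trivial. If $K$ is unramified, this contradicts the size of $S$ directly. If $K$ is ramified, we reach a contradiction by also moving the weight in a direction that leaves the outer exponents unchanged.

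The argument was suggested by the symmetry of the ghost series around the Steinberg slopes. It uses methods from the theory of $p$-adic differential equations, in particular Wronskian and cyclic vector estimates in the manner of Dwork and Robba \cite{DR}, \cite{Ke}. No automorphic forms are used.

\section{Preliminaries}

Let $n=[K:\Q_p]$, let $\pi$ be a uniformizer and let $K_0$ be the maximal unramified subfield of $K$. The coefficient field $L$ is finite over $\Q_p$ and is enlarged when necessary, and $\Sigma={\rm Hom}(K,L)$. We normalize $\val(p)=1$ and $|p|=p^{-1}$, and write $\lg$ for the real logarithm to the base $p$.

\subsection{The trianguline variety}
Let $R$ be the framed deformation ring of $\bar\rho$ and $\Xfrak$ its generic fiber. Let $\Tcal$ and $\Wcal$ be the spaces of characters of $K^\times$ and $\Ocal_K^\times$. Then $X=X_{\rm tri}(\bar\rho)\subset\Xfrak\times\Tcal^d$ is the Zariski closure of the set $U$ of pairs $(\rho,\delta)$ such that $\rho$ is trianguline with regular parameter $\delta$. We write $w_{i,\sigma}$ for the weight of $\delta_i$ at $\sigma\in\Sigma$.

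\begin{prop}[{\cite[2.2]{BHS}, \cite[Theorem 6.3.13]{KPX}}]\label{known}
{\rm (i)} The space $X$ is equidimensional of dimension $d^2+nd(d+1)/2$, and $U$ is Zariski open and dense.\\
{\rm (ii)} For $(\rho,\delta)\in X$, the representation $\rho$ has Sen weights $w_{i,\sigma}$ and is trianguline with a parameter that differs from $\delta$ by algebraic characters. In particular $\delta$ is a parameter if $w_{i,\sigma}-w_{j,\sigma}\notin\Z$ for all $\sigma$ and $i\neq j$.
\end{prop}

We put
\[a_k=(\delta_1\cdots\delta_k)(\pi),\quad s_k=\val(a_k),\quad a=a_1\cdots a_{d-1},\quad s=\val(a),\]
and call $s$ the \emph{slope}. By Kedlaya's slope theory, $s_k\geq0$ and $s_d=0$ on $U$, hence on $X$.

\subsection{Fredholm hypersurfaces}
A point of a closed polydisc is called \emph{generic} if its reduction avoids a hypersurface depending on the context.

\begin{lem}\label{fredholm}
Let $\Bbf$ be a closed polydisc. Let $Y$ be reduced, equidimensional of dimension $\dim\Bbf$ and finite over $\Bbf\times\Gm^{d-1}$, with coordinates $|a_k|\leq1$. Let $g$ be a bounded analytic function on $Y$, and let $\mathfrak u(b)$ be the maximum of $\lg|ga|$ on the fiber over $b$. Then $\mathfrak u=\max_{j\geq1}\frac1j\lg|F_j|$ for certain $F_j\in\Ocal(\Bbf)$. Consequently:\\
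{\rm (i)} The function $\mathfrak u$ attains its maximum at generic points.\\
{\rm (ii)} The maximum of $\mathfrak u$ on the polydisc obtained by shrinking $\Bbf$ by $p^{-r}$ around a given point is a convex function of $r\geq0$. It is finite if $g\neq0$.
\end{lem}
\begin{proof}
The map $\{g\neq0\}\to\Bbf\times\mathbb A^1$ given by $T=(ga)^{-1}$ is finite, since a bound on $|T|$ bounds all $|a_k|$ from below. Its image is a hypersurface that avoids $T=0$. On each polydisc $|T|\leq p^j$ it has a reduced equation equal to $1$ at $T=0$. The quotients of successive equations are units, so the equations converge to an entire series $1+\sum F_jT^j$. Now use the Newton polygon and the convexity of logarithmic Gauss norms.
\end{proof}

\subsection{Modules with connection}\label{kummer}
Let $\Ubb$ be the annulus $0<\val(z)\leq\frac32\val(\pi)$ over $K_0\otimes L$, with the semilinear Frobenius $\phi(z)=z^p$. We number its components $\Ubb_\tau$ cyclically, so that $\phi$ pulls functions on $\Ubb_{\tau+1}$ back to $\Ubb_\tau$. Each $\sigma\in\Sigma$ gives a \emph{marked point} $z_\sigma=\sigma(\pi)$ on one component $\Ubb_\tau$, and we write $\sigma|\tau$. Put $E_\sigma=1-z/z_\sigma$ and $E_\sigma^*=1-z_\sigma/z$ on this component, and $E_\sigma=E^*_\sigma=1$ on the others.

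A \emph{$(\phi,\nabla)$-module} is a vector bundle $M$ with a derivation $\vartheta$ over $z\frac d{dz}$ having at most simple poles at the zeros of the $\phi^j(E_\sigma)$, $j\geq0$, together with a horizontal isomorphism $\phi^*M\cong M$ where both sides are defined. Compare \cite{Ki2}.

Let $K_\infty=K(\pi^{1/p^\infty})$, where $\pi$ is chosen so that $K_\infty\cap K(\mu_{p^\infty})=K$. We embed functions on closed annuli into the perfect period rings $L\otimes\tilde{\bf B}^I$ by $z\mapsto[\pi^\flat]$. Thus $g(z)=[\varepsilon]^{c(g)}z$ for $g\in\Gcal_K$, and the $\Gcal_{K_\infty}$-invariants are the convergent series in $z^j$, $j\in\Z[1/p]$.

\begin{theo}[\cite{GP}, \cite{Ga}, \cite{KP}]\label{tau}
{\rm (i)} For small $\val(z)$, the $\Gcal_{K_\infty}$-invariant elements of $\tilde{\bf B}^I$ that are locally analytic for ${\rm Gal}(K_\infty(\mu_{p^\infty})/K)$ are the analytic functions of some $z^{1/p^j}$.\\
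{\rm (ii)} Let $\Omega$ be an affinoid and $\rho:\Gcal_K\to\GL_d(\Ocal^+(\Omega))$ a continuous representation. For some $\kappa_0>0$ there is a family $D$ of $(\phi,\nabla)$-modules on $\Omega\times\{0<\val(z)\leq\kappa_0\}$ with $\phi$-equivariant isomorphisms $D_x\otimes\tilde{\bf B}^I\cong\rho_x\otimes\tilde{\bf B}^I$ for $x\in\Omega$. The sections of $D_x$ are $\Gcal_{K_\infty}$-invariant and locally analytic, and the Lie algebra of ${\rm Gal}(K_\infty(\mu_{p^\infty})/K(\mu_{p^\infty}))$ acts on them by $\log[\varepsilon]\cdot\vartheta$.
\end{theo}

We consider characters of $\Ocal_K^\times$ of the form
\begin{equation}\label{weights}
x\longmapsto\prod\nolimits_{\varsigma\in\Sigma}\varsigma(x)^{\lambda_\varsigma}\exp\big(\epsilon_\varsigma\log\varsigma(x)\big)\cdot\big(\sigma(x)/\sigma'(x)\big)^\beta ,
\end{equation}
with $\lambda\in\Z^\Sigma$ and $\epsilon\in L^\Sigma$ small. If $K$ is unramified, then $\beta=0$. Otherwise $\sigma\neq\sigma'$ agree on $K_0$, and $\beta$ is restricted as follows. Let $p^{-1/(p-1)}/\varrho(\beta)$ be the geometric mean of $\max(|\beta|,|j|)$ over $j\in\Z$. As $|\beta|$ grows, $\varrho(\beta)$ decreases continuously from $1$ to $0$, and $(1+y)^\beta$ converges and has absolute value $1$ for $|y|<\varrho(\beta)$. Define $\theta(\beta)$ by
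\[\varrho(\beta)=|z_\sigma/z_{\sigma'}-1|\,p^{-\theta(\beta)}.\]
We require $\theta(\beta)\leq\val(\pi)/10$. Put $t=\lg|z/\pi|$. Then $(E^*_\sigma/E^*_{\sigma'})^\beta$ converges for $t>\theta(\beta)$, and $(E_\sigma/E_{\sigma'})^\beta$ converges for $t<-\theta(\beta)$.

Let $w=\lambda+\epsilon+\beta(1_\sigma-1_{\sigma'})$ be the weight of \eqref{weights}. Define linear forms $\mu_\tau,\mu^+_\tau$ on $L^\Sigma$ by
\[\mu^+_\tau(w)=\mu_\tau(w)+\sum\nolimits_{\varsigma|\tau}w_\varsigma=p\,\mu_{\tau+1}(w).\]
Their values do not depend on $\beta$. For $\alpha\in(K_0\otimes L)^\times$ let $M(w,\alpha)$ be the $(\phi,\nabla)$-module on $\Ubb$ with a generator $b$ such that
\[\vartheta b=\Big(\lfloor\mu(\lambda)\rfloor+\mu(\epsilon)+\sum_{j\geq0,\,\varsigma}w_\varsigma\,\vartheta\log\phi^j(E_\varsigma)\Big)b,\qquad
\phi(b)=\alpha z^c\prod_\varsigma(E^*_\varsigma)^{-w_\varsigma}\,b.\]
Horizontality determines the integers $c_\tau$, and $|c_\tau|\leq p$.

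\begin{prop}\label{model}
Let $\rho_x$ be trianguline with a parameter $\delta$ such that all $\delta_i|_{\Ocal_K^\times}$ have the form \eqref{weights}. For $i\neq j$ assume $w_{i,\varsigma}-w_{j,\varsigma}\notin\Z$ and $\val\mu_\tau(\epsilon_i-\epsilon_j)\in\Q\setminus\Z$. Then $D_x$ extends to a $(\phi,\nabla)$-module $M_x$ on $\Ubb$ which is a successive extension of modules $M(w_i,\alpha_i)$ with $\sum_\tau\val(\alpha_{i,\tau})=\val\delta_i(\pi)$.
\end{prop}
\begin{proof}
Let $M$ be a successive extension of modules $M(w,\alpha)$. Consider the two circles $\val(z)/\val(\pi)\in\{\frac3{2p},\frac32\}$. There $|\log[\varepsilon]|<p^{-1/(p-1)}$, and $\vartheta$ has norm $\leq1$ in a suitably scaled triangular basis. Moreover $\log[\varepsilon]$ is divisible by the $E_\varsigma$. So the Taylor series $\exp(c(g)\log[\varepsilon]\vartheta)$ converges between these circles and defines a $\Gcal_K$-action. By Frobenius we obtain a $\Gcal_K$-equivariant $\phi$-module over the rings $\tilde{\bf B}^I$, which is the same as a $(\phi,\Gamma)$-module over the Robba ring $\Rcal$ of $K$, see \cite{Be}.

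This exact functor is fully faithful. Indeed, by Theorem \ref{tau} (i) the matrix of a morphism is a function of some $z^{1/p^j}$ for small $\val(z)$, and it is horizontal. Compatibility with $\phi$ lowers $j$ to $0$. Hence its expansion in the powers of $z$ has only integral exponents, on every interval $I$. The same argument applies to isomorphisms with $D_x$.

Next we identify the objects of rank one. Solve $\phi(h_\varsigma)=E^*_\varsigma h_\varsigma$, taking for the $h_\varsigma$ the conjugates of a single element of $1+\pi(\Ocal_K\otimes W(\mathbb C_p^\flat))$. They are overconvergent, as the equation is. The element $h_\varsigma z^{\mu(1_\varsigma)}\prod_j\phi^j(E_\varsigma)$ is a $\phi$-eigenvector with a simple zero at the point of the Fargues--Fontaine curve given by $\varsigma$ and no other zero. So it is a Lubin--Tate period, on which inertia acts through $\varsigma$. For small $\val(z)$ we have $|h_\sigma/h_{\sigma'}-1|<\varrho(\beta)$. Hence $\prod h_\varsigma^{w_\varsigma}z^{\mu(\lambda)-\lfloor\mu(\lambda)\rfloor}b$ is defined and analytic in $(\epsilon,\beta)$. It is a $\phi$-eigenvector. Inertia acts on it through \eqref{weights} when $\epsilon$ and $\beta$ are sufficiently divisible integers, and therefore always. Thus $M(w_i,\alpha_i)$ corresponds to $\Rcal(\delta_i)$ for a suitable $\alpha_i$, whose valuation is found by comparing slopes.

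It remains to see that the functor is surjective on ${\rm Ext}^1$. Let $A$ be the annulus $\frac5{4p}\leq\val(z)/\val(\pi)\leq\frac32$. Frobenius maps its outer end $[\frac5{4p},\frac3{2p}]$ to its inner end $[\frac54,\frac32]$. On both ends the connection on ${\rm Hom}(M(w_j,\alpha_j),M(w_i,\alpha_i))$ is equivalent to $\vartheta+\mu$ with $\mu\notin\Q_p$, which is bijective. So an extension of connections on $A$ splits uniquely on the ends and has a unique Frobenius structure. Hence ${\rm Ext}^1$ is the cokernel of $\vartheta$ on $A$, which is right exact, and it suffices to treat two modules of rank one.

In a suitable basis the connection on $A$ is $\vartheta+\text{const}+\sum w_\varsigma z/(z-z_\varsigma)$. The $n$ classes $z/(z-z_\varsigma)$ are independent in the cokernel. Indeed, by uniqueness on the ends, a primitive of a linear combination extends to $\mathbb P^1$ and vanishes at $0$, so it is zero. As $\dim H^1(\Rcal(\delta_i/\delta_j))=n$ by \cite[6.2]{KPX}, the injective map on ${\rm Ext}^1$ is bijective.
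\end{proof}

\section{Construction of a finite map}

Let $\mathbb D$ be the open unit disc and $m_0=d^2+nd(d-1)/2$. This section proves the following.

\begin{theo}\label{finite}
There are $y_1,\dots,y_{m_0}$ in the maximal ideal of $R$ such that
\[(\delta|_{\Ocal_K^\times},\,y,\,a_1,\dots,a_{d-1}):X\longrightarrow\Wcal^d\times\mathbb D^{m_0}\times\Gm^{d-1}\]
is finite.
\end{theo}

\subsection{Uniform overconvergence}
We write $\Rcal$ as a finite product of rings of Laurent series in a variable $X_K$. Let $|\cdot|_\kappa$ be the Gauss norm at $\val(X_K)=\kappa$, and let $T=[\varepsilon]-1$. Arguments with fields are applied to each factor.

\begin{prop}\label{uniform}
Let $\mathcal U\subset\Wcal$ be an affinoid. There are $\omega,C>0$ and $\gamma\in\Gamma$ of infinite order with the following property. Let $V$ be a lift of $\bar\rho$ to $\Ocal_L$ which is trianguline with all $\delta_i|_{\Ocal_K^\times}\in\mathcal U$. After enlarging $L$, the \'etale $(\phi,\Gamma)$-module of $V$ has a basis $e$ such that for all $\kappa\leq\omega$:\\
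{\rm (i)} the matrices of $\phi$ and of the elements of $\Gamma$, and their inverses, have norm $\leq p^{C\kappa}$;\\
{\rm (ii)} the coordinates of $(\gamma-1)^je_i$ have norm $\leq p^{(C-j)\kappa}$ for all $j\geq0$.
\end{prop}
\begin{proof}
Let $\gamma$ have cyclotomic character $1+p^q$ and put $\varpi=(1+T)^{p^{q-1}}-1$, so that
\[\gamma\big((1+T)^j\phi(v)\big)=(1+T)^j\phi\big((1+\varpi)^j\gamma v\big).\]
For $q$ large and $\kappa$ small, $\gamma-1$ has norm $<|\varpi|_\kappa$ on $\Rcal$, see \cite{CC}. The same holds on all $\Rcal(\delta_i)$ and $\Rcal(\delta_i/\delta_j)$ for $\kappa<\omega$, with $q$ and $\omega$ depending only on $\mathcal U$. Indeed, as $\Gamma$-modules these are fibers of a line bundle over an affinoid. So for large $q$ they have generators with $|\gamma b/b-1|\leq p^{-1}$ on a fixed fundamental annulus, and by Frobenius for all smaller $\kappa$. In particular $\gamma-1$ is bijective on their parts $\psi=0$ over $(0,\kappa)$, if $p\kappa\leq\omega$.

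\emph{Step 1: ${\bf D}={\bf D}^\dagger_{\rm rig}(V)$ has a triangulated model over $(0,\omega)$.} Suppose that it has one over $(0,\kappa)$ with $p\kappa\leq\omega$. Choose a triangular basis lifting the images under $\phi$ of generators of the graded pieces. By the bijectivity above we can change it, one superdiagonal at a time, so that the matrix of $\gamma$ has entries in $\phi(\Rcal)$. The components of the new basis vectors in ${\bf D}^{\psi=0}$ satisfy the same triangular equations, hence vanish. So the basis is $\phi(b)$ for some basis $b$, and $b$ gives a model over $(0,p\kappa)$.

\emph{Step 2: bounds for $\psi$ and $\gamma-1$.} Let $e^\circ$ be an overconvergent basis of the \'etale module of $V$, see \cite{CC}. Let $F_\kappa$ be the completed fraction field at $\kappa$. On ${\bf D}_\kappa={\bf D}\otimes F_\kappa$ put
\[\|v\|_\kappa=\lim\nolimits_j|\phi^j(v)|_{\kappa/p^j},\]
with coordinates taken in $e^\circ$. The limit exists because the matrix of $\phi$ and its inverse have norm $p^{O(\kappa)}$ as $\kappa\to0$. It does not depend on $e^\circ$, so $\Gamma$ and $\phi$ are isometries. We claim
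\begin{equation}\label{psi}
\|\psi v\|_\kappa\leq|\varpi|_\kappa^{-pd}\|v\|_{\kappa/p},\qquad\|(\gamma-1)^jv\|_\kappa\leq|\varpi|_\kappa^{j-d}\|v\|_\kappa .
\end{equation}
We may assume $\kappa$ rational. View ${\bf D}_{\kappa/p}=\bigoplus_{j<p}(1+T)^j\phi({\bf D}_\kappa)$ as a space of dimension $pd$ over $F_\kappa$, with the operator $\Theta=\varpi^{-1}(\gamma-1)$. In a suitably scaled triangular basis, $\Theta$ is congruent to $j$ on the $j$-th summand. Hence $\Lambda=\sum_i\Ocal_{F_\kappa}\Theta^iv$ is finitely generated and contains $\phi\psi v=v-\lim_i\Theta^{(p-1)p^i}v$. The operator $\Theta$ is linear modulo the maximal ideal. So by Cayley--Hamilton and Nakayama, $\Lambda$ is generated by the $\Theta^iv$ with $i<pd$. As $\|\Theta\|\leq|\varpi|^{-1}$, the first bound follows. The same argument in ${\bf D}_\kappa$ gives the second, since $(\gamma-1)^jv\in\varpi^j\Lambda$.

\emph{Step 3: the basis.} Fix a basis $\bar e$ of the \'etale module of $\bar\rho$ in which the matrix of $\phi$ has no poles, and let $e^\circ$ lift $\bar e$. For large $j$, lift $\phi^j(\bar e_i)$ to a vector whose coordinates are integral power series, and apply $\psi^j$. By \eqref{psi} we obtain lifts $e_i$ of $\bar e_i$, defined over $(0,\omega)$, with $\|e_i\|_\kappa\leq p^{C\kappa}$. In the same way we obtain sections $\ell_i$ of the dual.

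The function $\det(\ell_i(e_j))$ has a fixed invertible reduction. So the logarithm of its norm is convex and lies between $-C\kappa$ and $C\kappa$. Hence it has a bounded number of zeros over $(0,\omega/2]$, and the dual basis of $e$ has norm $\leq p^{C\kappa}$. Suppose that $e$ is not a basis at such a zero $X_K=x_0$. Then a constant combination $\sum c_ie_i$ with $\max|c_i|=|c_{i_0}|=1$ vanishes there, and we replace $e_{i_0}$ by $(X_K-x_0)^{-1}\sum c_ie_i$. This increases $C$ by at most $1$. After a bounded number of steps $e$ is a basis over $(0,\omega/2]$. Now (i) and (ii), for a smaller $\omega$, follow from Step 2.
\end{proof}

\subsection{Application of the Emerton--Gee stack}
\begin{proof}[Proof of Theorem \ref{finite}]
By \cite[Theorem 1.2.1 and 3.6]{EG}, the stack $\mathcal X_d$ of \'etale $(\phi,\Gamma)$-modules is a Noetherian formal algebraic stack, $\mathcal X_{d,\rm red}$ is of finite type over $\mathbb F_p$ of dimension $nd(d-1)/2$, and $\Spf R\to\mathcal X_d$ is versal of relative dimension $d^2$. So the ideal $J\subset R$ of $\mathcal X_{d,\rm red}$ satisfies $\dim R/J=m_0$. Let $y$ be a system of parameters of $R/J$.

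Consider all points $x\in X$ over an affinoid of $\Wcal^d$. By Proposition \ref{known} (ii), Proposition \ref{uniform} applies to them with common constants, and we may take $\omega\leq1$. Reduce the matrices modulo the elements of valuation $\geq\omega$. They become Laurent series with poles of bounded order, and the matrix of $\gamma^{p^j}$ tends to $1$ uniformly. They therefore define a map $\Spec B\to\mathcal X_d$, where $B=\prod_x\Ocal_{L_x}/p^\omega$. The ideal of $\mathcal X_{d,\rm red}$ becomes nilpotent in $B$. Thus $|J|\leq p^{-c}$ at all these points, for some $c>0$.

It follows that the preimage of an affinoid $Q$ of the target maps to a relatively compact affinoid of $\Xfrak$. This preimage is closed in $\Xfrak\times Q$, as $a_d$ is determined by $\det\rho$. So it is affinoid and proper over $Q$, hence finite.
\end{proof}

Let $Z$ be an irreducible component of $X$, and let $\Bbf\to\Wcal^d\times\mathbb D^{m_0}$ be any map from a closed polydisc. Then Lemma \ref{fredholm} applies to the reduced pullback of $Z$. Indeed, its fibers over $\Bbf$ are discrete because $|a_k|\leq 1$, and its components have dimension $\geq\dim\Bbf$ because $\Wcal^d\times\mathbb D^{m_0}$ is smooth of dimension $\dim Z$.

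\section{Bounding the slope}

For $\lambda\in(\Z^\Sigma)^d$ let $\Bbf(\lambda,r)\subset\Wcal^d$ be the polydisc of characters \eqref{weights} with $\val(\epsilon)\geq r$ and $\beta=0$. Fix $\lambda^\circ$ and a large $r_*$, and put $\Bbf_*=\Bbf(\lambda^\circ,r_*)\times\{|y|\leq|p|\}$.

\begin{theo}\label{bound}
There is a constant $S_{\max}$ such that every irreducible component $Z$ of $X$ having a point over $\Bbf_*$ has such a point with $s\leq S_{\max}$.
\end{theo}

Suppose that the least slope $S_0$ on $Z$ over $\Bbf_*$ is large. We fix the $y$-coordinate of a point attaining it, and from now on only consider points of $Z$ with this coordinate. Put $r_-=\lfloor\frac34\lg S_0\rfloor+\frac12$, and let $S\geq S_0$ be the least slope over $\Bbf(\lambda^\circ,r_-)$. By Lemma \ref{fredholm} (ii), applied on $\Bbf(\lambda^\circ,r_*-1)$, we have $S=O(S_0\lg S_0)$. Hence $p^{r_-}=S^{3/4+o(1)}$. Put
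\[r_0=\lceil6\lg S\rceil+\tfrac12,\qquad r_1=\lfloor S^{1/10}\rfloor+\tfrac12,\qquad\theta=1/\lfloor S^{19/20}\rfloor .\]
Thus $\lg S\ll S\theta\ll r_1$, and $\theta^{-1}\lg S=o(S)$.

We fix a small constant $\eta>0$, and then a constant $\theta_0$ that is small compared with $\eta$. If $K$ is unramified, $\theta_0=\beta_0=0$. Otherwise, for each $\sigma$ let $z_{\sigma'}$ be a marked point closest to $z_\sigma$, and choose $\beta_0$ with $\theta(\beta_0)=\theta_0$. We take $\theta_0>0$ rational and such that $\val(\beta_0)\notin\Z$ for every $\sigma$. No constant below depends on $Z$, and those in expressions such as $C\eta S$ or $C\theta_0S$ do not depend on $\eta$ or $\theta_0$ either.

\subsection{Norms and exponents}
We use the weights \eqref{weights} with parameters $(\lambda_i,\epsilon_i,c_i\beta)$, where $\lambda=O(S)$ and $c_1,\dots,c_d$ are fixed units with distinct reductions. By Theorem \ref{finite} all representations that occur lie in a fixed affinoid $\Omega\subset\Xfrak$. Let $D$ be the family given by Theorem \ref{tau}. We rename its coordinate $u$ and put $z=u^N$, where $N$ is a fixed large power of the cardinality of the residue field of $K$. Whenever Proposition \ref{model} applies, Frobenius identifies $D_x$ with the pullback of $M_x$ to this cover of $\Ubb$.

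Over a large closed annulus we write $D$ as a direct summand of a free module. This gives norms $\|\cdot\|$ on $D$, its dual and their exterior powers, and finite sets of generators. The operators $\phi^{\pm1}$ and $\vartheta$ are uniformly bounded at Berkovich points of bounded distance from the skeleton. For a section $v$, the function $\lg\|v\|$ is subharmonic in the sense of \cite{BR}, and in particular convex in $t$ on the skeleton.

Put $l=(1-1/p)\val(\pi)$. On each $\Ubb_\tau$ the connection has no pole on the \emph{edge} $0<t<l$. Put $\mu_{i}=N\mu^+_\tau(\epsilon_i)$ and $\mu_I=\sum_{i\in I}\mu_i$. A point is \emph{good of depth $r$} if
\begin{itemize}
\item $\val(\epsilon)\geq r$, and $w_{i,\varsigma}-w_{j,\varsigma}\notin\Z$ for $i\neq j$;
\item for all $\tau$ and all $I\neq J$ of equal size, $\val(\mu_I-\mu_J)$ is not an integer and is at most $r+O(1)$.
\end{itemize}
For $r\notin\Z$ this holds over generic points of $\val(\epsilon)\geq r$. The depth will always lie in $[r_--1,r_1]$.

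At a good point let $b_{[k]}=b_1\wedge\dots\wedge b_k$ generate the determinant of the $k$-th step of the flag of $M_x$, and put $\Psi_k=\lg\|b_{[k]}\|$. Then
\begin{equation}\label{period}
\Psi_{k,\tau}(l+t/p)=\Psi_{k,\tau+1}(t)+\val(\alpha_{1,\tau}\cdots\alpha_{k,\tau})+O(1).
\end{equation}
By convexity $\Psi_k$ is Lipschitz with constant $O(s+1)$ for $t\geq-\val(\pi)/3$. The function $\Psi_d$ is harmonic up to $O(1)$, since the dual of $b_{[d]}$ is also a section.

\begin{lem}\label{wronski}
Let $\partial$ be a derivation of bounded norm on a normed $d$-dimensional space over the field of functions on a circle of irrational radius. Let $f_1,\dots,f_d$ be a basis with $\partial f_i=\omega_if_i$. Assume $|(\partial+\omega_i-\omega_j)h|\geq\kappa|h|$ for all $h$ and $i\neq j$. Then
\[\prod\|f_i\|\leq(C/\kappa)^{d(d-1)/2}\,\|f_1\wedge\dots\wedge f_d\|.\]
\end{lem}
\begin{proof}
Choose a linear form $\ell$ of norm $1$ such that $h_i=\ell(f_i)$ satisfies $|h_i|=\|f_i\|$ for all $i$. The Wronskian $\det((\partial^j\ell)(f_i))=\det((\partial-\omega_i)^jh_i)$ is bounded by $C^{d(d-1)/2}\|f_1\wedge\dots\wedge f_d\|$. It equals $h_1^d$ times the analogous Wronskian of the $(\partial-\omega_i+\omega_1)(h_i/h_1)$, $i\geq2$. By induction its norm is at least $\kappa^{d(d-1)/2}\prod|h_i|$.
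\end{proof}

By continuity such bounds extend to rational radii. On an edge put
\[\Phi_i=z^{\lfloor\mu^+_\tau(\lambda_i)\rfloor}\prod\nolimits_\varsigma\Big(E^*_\varsigma\prod\nolimits_{j\geq1}\phi^j(E_\varsigma)\Big)^{w_{i,\varsigma}} .\]
The product converges and has absolute value $1$
\begin{itemize}
\item on $[l/3,2l/3]$, always;
\item on $[S^{-1/2},l-S^{-1/2}]$, if $\beta=0$;
\item on $[\theta_0+\theta,l-\theta_0-\theta]$, if $r\geq r_0$ and $|\beta|\leq|\beta_0|$.
\end{itemize}
Let $\partial_u=N\vartheta$. On these intervals $\partial_u+\mu_i-\mu_j$ is invertible with inverse of norm $O(p^r)$. So $b_i/\Phi_i$ lifts uniquely to a section $f_i$ of the $i$-th step of $M_x$ with $\partial_uf_i=\mu_if_i$. We write $f_I$ for the exterior products, $f_I^*$ for the dual basis and $\Pi_I=f_I\otimes f_I^*$, and $[k]=\{1,\dots,k\}$.

By Lemma \ref{wronski} we have $\|\Pi_I\|\leq p^{O(r)}$, and the sum of the convex functions $\lg\|f_i\|$ is affine up to $O(r)$. Hence each of them is:
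\[\lg\|f_i\|=\nu_{i,\tau}\lg|u|+\text{const}+O(r).\]
We fix the \emph{exponents} $\nu=(\nu_{i,\tau})$ by using the chord over $[l/3,2l/3]$. Up to $O(r)$, the function $\Psi_k$ is affine on these intervals, of slope
\[n_{k,\tau}=\sum\nolimits_{i\leq k}\big(\mu^+_\tau(\lambda_i)+\nu_{i,\tau}/N\big).\]
By \eqref{period} and convexity, $s=O(S)$ if and only if $\nu=O(S)$. In this case
\begin{equation}\label{slope}
s_k=l\sum\nolimits_\tau n_{k,\tau}+o(S)\qquad\text{if }\beta=0 .
\end{equation}
Write $h_m$ for the coefficient of $u^m$ in a function $h$. For a generator $\ell$ of the dual, Cauchy's estimate gives
\begin{equation}\label{cauchy}
\lg\|\ell(f_i)_mu^mf_i^*\|_{l/2}\leq O(r)-c\,|m-\nu_{i,\tau}|
\end{equation}
with $c>0$. The left side is $\geq0$ if $\ell$ and $m$ are such that $|\ell(f_i)_mu^m|=\|f_i\|$ at $t=l/2$. We then call $(\ell,m)$ \emph{dominant} for $f_i$. The vector in \eqref{cauchy} is an eigenvector of $\partial_u$ with eigenvalue $m-\mu_i$.

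For a polynomial $P$ with coefficients analytic in the weight, the Laurent coefficients of the coordinates of $P(\partial_u)\ell$ are bounded analytic functions on the pullback of $Z$ to a polydisc. They are defined at all points, good or not. This is how we produce functions for Lemma \ref{fredholm}.

\subsection{Choice of the weight}
Let $x_0$ be a point of slope $S$ over a generic point of $\Bbf(\lambda^\circ,r_-)$. We may change the center $\lambda^\circ$ by multiples of a suitable integer of size $S^{3/4+o(1)}$ without changing this polydisc or the functions $\Psi_k$. The forms $\mu^+_\tau$ are linearly independent. So we can choose a center $\lambda=O(S)$ such that
\[\nu(x_0)=\nu^*+o(S),\qquad\nu^*_{i,\tau}=-3nd^2\,i\,\eta S .\]
We keep this $\lambda$. The points of interest have $|\beta|\leq|\beta_0|$.

\begin{lem}\label{propagate}
Let $x$ be good of depth $\geq r_-$, with $|\beta|\leq|\beta_0|$ and $s(x)=O(S)$. Then there is a good point $x'$ of depth $r_1$ with $\beta=0$ and $\nu(x')=\nu(x)+o(S)$.
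\end{lem}
\begin{proof}
Let $H=\lceil S^{6/5}\rceil$. For each $(i,\tau)$ let $(\ell,m)$ be dominant for $f_i$ at $x$, and put
\[P(Y)=\frac1{Y-m+\mu_i}\prod_{j=1}^d\binom{Y+\mu_j+H}{2H+1}.\]
This polynomial vanishes at all $m'-\mu_j$ with $|m'|\leq H$, except at $m-\mu_i$. There it has absolute value $\geq p^{-O(r)}$, because $|m'+\mu_j-\mu_i|\geq|m'|$ for $m'\in\Z$. At distance $\leq p^{1-r_-}$ from $\Z_p$ we have $\lg|P|\leq O(Hp^{-r_-}+\lg H)=O(S^{1/2})$.

Let $g_{i,\tau}$ be the Laurent coefficient of a coordinate of $P(\partial_u)\ell$ that realizes the norm at $x$ and $t=l/2$, scaled accordingly. Then $\lg|g_{i,\tau}|\leq O(S^{1/2})$ at good points, and $\lg|g_{i,\tau}(x)|\geq-O(r_1)$. Apply Lemma \ref{fredholm} to
\[\sum\lg|g_{i,\tau}|-s/\lceil S^{1/2}\rceil\]
on the polydisc $\val(\epsilon)\geq r_--1$, $\theta(\beta)\leq\val(\pi)/10$. Its maximum is $O(S^{1/2})$. It is $\geq-O(S^{1/2})$ at $x$, which lies in a concentric polydisc smaller by a fixed factor. By convexity it is $\geq-O(r_1S^{1/2})$ at some $x'$ over a generic point of $\val(\epsilon)\geq r_1$, $\val(\beta)\geq r_1+1$. At this point $\beta$ can be absorbed in $\epsilon$.

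We get $s(x')=O(S^{11/10})$, so by \eqref{cauchy} the terms with $|m'|>H$ are negligible at $x'$. We also get $\lg|g_{i,\tau}(x')|\geq-O(S^{3/5})$. Now \eqref{cauchy} gives $\nu_{i,\tau}(x')=m+O(S^{3/5})$.
\end{proof}

Applied to $x_0$, the lemma yields a good point $x_1$ of depth $r_1$ with $\beta=0$ and $\nu(x_1)=\nu^*+o(S)$. We call a point \emph{near} if it is good of depth $\geq r_0$, with $|\beta|\leq|\beta_0|$ and $|\nu-\nu^*|\leq\eta S$ in the maximum norm. The minimality of $S$ enters through the next statement.

\begin{cor}\label{order}
Let $\nu'\neq\nu^*$ be obtained by permuting the $\nu^*_{i,\tau}$ for each $\tau$. Then no good point of depth $\geq r_0$ with $|\beta|\leq|\beta_0|$ satisfies $|\nu-\nu'|\leq\eta S$.
\end{cor}
\begin{proof}
Otherwise Lemma \ref{propagate} gives a point $x'$ over $\Bbf(\lambda^\circ,r_-)$ with almost the same exponents. By \eqref{slope},
\[s(x')-s(x_0)=\tfrac lN\sum\nolimits_{i,\tau}(d-i)\big(\nu_{i,\tau}(x')-\nu^*_{i,\tau}\big)+o(S)<0.\qedhere\]
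\end{proof}

\subsection{The maximum principle}
Put $t_-=\theta_0+2\theta$ and $t_+=l-t_-$. Let $j=r_0-\frac12$. At distance $\leq p^{-r_0}$ from $\Z_p$, the polynomial $\binom{Y-m-1}{p^j-1}$ is congruent to $1$ near $m+p^j\Z_p$ and to $0$ elsewhere. Let $P_m$ be its $p^i$-th power for a very large $i$. At good points of depth $r\geq r_0$ with $|\beta|\leq|\beta_0|$, the operator $P_m(\partial_u)$ has norm $p^{O(r)}$ on $[t_-,t_+]$. If moreover $s\leq S^3$ and $|m|\leq S^2$, then on this interval
\begin{equation}\label{extract}
P_m(\partial_u)\ell=\sum\nolimits_I\ell(f_I)_m\,u^mf^*_I+O(p^{-S^4})
\end{equation}
for the generators $\ell$ of $\bigwedge^kD^\vee$. Indeed, the other terms of degree congruent to $m$ modulo $p^j$ have norm $\leq p^{O(S^3)-c\theta S^6}$.

In this subsection $\Bbf$ is a polydisc of parameters $(\epsilon,\beta)$ with $|\beta|\leq|\beta_0|$, whose generic points are good of depth $r\geq r_0$.

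\begin{lem}\label{max}
Let $x$ be a near point over $\Bbf$ with $|\nu(x)-\nu^*|\leq\eta S/2$. Let $G$ be a bounded analytic function with $\lg|G|\leq O(S)$ at good points and $\lg|G(x)|\geq-O(S)$. Then there is a near point $x'$ over a generic point of $\Bbf$ with
\[|\nu(x')-\nu(x)|\leq\eta S/4,\qquad\lg|G(x)|\leq\lg|G(x')|+O(r).\]
\end{lem}
\begin{proof}
Define $g_{i,\tau}$ as in the proof of Lemma \ref{propagate}, but with $P_m$ in place of $P$. Then $\lg|g_{i,\tau}(x)|\geq-O(1)$. Let $C$ be a large integer. By Lemma \ref{fredholm} (i), the function
\[\lg|G|+C\sum\lg|g_{i,\tau}|-s/\lceil S\rceil\]
is at least as large at some $x'$ over a generic point as at $x$. This gives the second inequality, and $s(x')\leq S^3$. By \eqref{extract} and \eqref{cauchy}, each $\nu_{i,\tau}(x)$ is within $\eta S/4$ of some $\nu_{j,\tau}(x')$. By Corollary \ref{order} we have $j=i$.
\end{proof}

\begin{lem}\label{functions}
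Fix $k$, $\tau$ and a near point $x$ over $\Bbf$. Assume one of the following:\\
{\rm (a)} $t=t_-$, and $\zeta$ is the point $l+t_-/p$ of the skeleton;\\
{\rm (b)} $\epsilon$ is constant on $\Bbf$, $t=2\theta_0>0$, and $\zeta$ is a point of type $2$ at bounded distance from the skeleton which retracts to $[-\theta_0,3\theta_0]$.\\
Then there is a bounded analytic function $G$ with $\lg|G|\leq O(S)$ at good points and
\[\lg|G|\leq\Psi_k(\zeta)-\Psi_k(t)+\lg\|\Pi_{[k]}\|_t+O(1)\]
at near points, with equality at $x$.
\end{lem}
\begin{proof}
Let $\ell$ and $v$ be generators of $\bigwedge^kD^\vee$ and $\bigwedge^kD$, and let $m'\in\Z$. Let $\gamma_m$ be the coefficient of $u^{m+m'}$ in $(P_m(\partial_u)\ell)(v)$. Let $\Xi$ be the part of
\[\Phi_1\cdots\Phi_k\sum\nolimits_{|m|\leq S^2}\gamma_mu^m\]
in degrees between $-CS$ and $CS$. Here $C$ is so large that at near points this truncation changes $\ell(b_{[k]})$ negligibly at $\zeta$. By \eqref{extract}, at a near point the sum equals $\sum_I\ell(f_I)\,f^*_I(v)_{m'}$ on $[t_-,t_+]$, up to a relative error $p^{-c\theta S^2}$. We claim that at $\zeta$
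\[\Xi=\ell(b_{[k]})\,f^*_{[k]}(v)_{m'}+o\big(\|b_{[k]}\|_\zeta\,\|f^*_{[k]}\|_t\,|u|_t^{-m'}\big).\]
In case (a), the exponents decrease with gaps $\geq\eta S$. So at $t_+$ the terms $I\neq[k]$ have relative size $\leq p^{-c\eta S}$. Passing from $t_+$ to $\zeta$ after truncation loses at most a factor $p^{C(\theta_0+\theta)S}$, and $\theta_0\ll\eta$. In case (b) we remove these terms altogether. Namely, we replace $P_m$ by a polynomial approximating the characteristic function of $m-\mu_{[k]}+p^j\Z_p$ on the compact set $\bigcup_I(\Z_p-\mu_I)$.

Choose $\ell$, $v$ and $m'$ so that they realize the two norms at $x$. Let $G$ be the value of $\Xi$ at a generic point of the disc $\zeta$, multiplied by a constant of absolute value $|u|_t^{m'}|\Phi_1\cdots\Phi_k|_t^{-1}$. The bound at all good points follows from $|\gamma_m|\,|u|_t^{m+m'}\leq p^{O(r_1)}$ and the truncation.
\end{proof}

\begin{prop}\label{angle}
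Let $x$ be near with $|\nu(x)-\nu^*|\leq\eta S/2$. Then $\|\Pi_i\|_{t_-}\leq S^{O(1)}$ for all $i$ and $\tau$.
\end{prop}
\begin{proof}
Let $\Bbf$ be the polydisc $\val(\epsilon)\geq r_0$, with $\beta$ fixed. Let $G$ be $a_k$ times the product over $\tau$ of the functions in Lemma \ref{functions} (a). By \eqref{period} the terms $\Psi_k$ cancel against $a_k$. Thus $\lg|G|\leq\sum_\tau\lg\|\Pi_{[k]}\|_{t_-}+O(1)$ at near points, with equality at $x$. At depth $r_0$ the right side is $O(\lg S)$. So Lemma \ref{max} gives $\|\Pi_{[k]}\|_{t_-}\leq S^{O(1)}$ at $x$. By Cramer's rule $\|\Pi_1+\dots+\Pi_k\|\leq\|\Pi_{[k]}\|$.
\end{proof}

At depth $r_1$ this is much better than the general bound $p^{O(r_1)}$. We need two more remarks about near points of depth $r_1$.

First, expanding coordinates in $1,u,\dots,u^{N-1}$ embeds $M_x$ into a free module on the $z$-annulus. Let $\|\cdot\|^\circ$ be the resulting norms on $M_x$ and its exterior powers, and let $\Psi_k^\circ=\lg\|b_{[k]}\|^\circ$. On vectors of $M_x$ this norm is equivalent to the maximum of $\|\cdot\|$ over the fiber of the cover. By Frobenius there are eigenbases on the inner side $t<0$ as well, with exponents of size $\leq C\eta S$. The eigenbases show that $\Psi_d^\circ\leq\Psi_d+O(r_1)$ at $t=-\val(\pi)/3$ and $t=l/2$. By subharmonicity this holds at all points in between. Therefore
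\begin{equation}\label{circ}
\Psi^\circ_k=\Psi_k+O(r_1),\qquad\text{and the Laplacian $\Delta\Psi^\circ_d$ has mass $O(r_1)$}
\end{equation}
on a slightly smaller annulus. From now on all norms are $\|\cdot\|^\circ$.

Second, we extend $M_x$ from $t\leq l/2$ over the disc around $z=\infty$ by declaring the $f_i$ to be a basis. The connection has a logarithmic pole at $\infty$, where $\vartheta$ acts by $\sum\mu^+_\tau(\epsilon_i)\Pi_i(\infty)$. The graded pieces are generated by $g_i=f_i\prod(E^*_\varsigma)^{w_{i,\varsigma}-\lambda_{i,\varsigma}}$, and $g_i$ is a meromorphic multiple of $b_i$.

Let $v$ be a section of an exterior power over this disc. Its coordinates in the basis $f_I$ have norms that do not increase with $t$. So $\lg\|v\|$ increases by at most $C\eta S$ on $[l/4,l/2]$. By convexity
\begin{equation}\label{slow}
\tfrac d{dt}\lg\|v\|\leq C\eta S
\end{equation}
on every interval $(t,l/4]$ to which $v$ extends without poles.

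\subsection{The unramified case}
\begin{proof}[Proof of Theorem \ref{bound} for unramified $K$]
We work at $x_1$ and show that
\begin{equation}\label{lambda}
-\lambda_{j,\tau}\leq C\eta S\qquad\text{for all $j$ and $\tau$}.
\end{equation}
This suffices. Indeed $l\sum_\tau\mu^+_\tau(\lambda_i)=\sum_\tau\lambda_{i,\tau}$, so \eqref{slope} and $s_d=0$ give
\[s_k\leq-\sum\nolimits_{i>k,\,\tau}\lambda_{i,\tau}+C\eta S\leq C'\eta S .\]
For small $\eta$ this contradicts $s(x_1)\geq S$.

Fix $\tau$ and scale $z$ so that the marked point is $1$. The local exponents $w_i$ at $1$ are distinct modulo $\Z$, so the completion of $M_x$ there is a direct sum of lines. Multiply the $i$-th line by $(z-1)^{-\lambda_i}$. Extend the resulting bundle over $\infty$ as above, and over $0$ in the same way by the inner eigenbasis. We obtain a bundle on $\mathbb P^1$ whose graded pieces are trivialized by the $g_i$. So it is trivial. Let $W$ be its space of global sections. On $W$,
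\[\vartheta=A=A_0+\tfrac z{z-1}A_1,\]
where $A_0,A_1$ are constant triangular matrices with diagonal entries of norm $\leq p^{-r_1}$. For $v\in\bigwedge^iW$, both outward slopes of $\lg\|v\|$ at $t=0$ are $\leq C\eta S$, by \eqref{slow} and its analogue on the inner side.

\emph{Step 1. At $t=0$ the space $W$ has a triangular basis $q$ which is orthonormal over the function field up to $S^{O(1)}$, and in which $|A_0|,|A_1|\leq S^{O(1)}$.} Gaussian elimination with maximal pivots writes a triangular basis as $q=eQ$, with $e$ orthogonal and $Q$ unipotent and meromorphic. We may assume $e$ orthonormal. After a constant change of $q$ we have $Q(z_0)=1$, for a point $z_0$ in a residue disc containing neither $1$ nor a pole of $Q$. The matrix $B$ of $\vartheta$ in $e$ is bounded and triangular, and $\vartheta Q+BQ=QA$. By induction on $j-i$ we may assume
\[|\vartheta Q_{ij}-A_{ij}+(A_{ii}-A_{jj})Q_{ij}|\leq S^{O(1)} .\]
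Take constant terms of the Laurent expansions on both sides of $t=0$. This bounds $A_{ij}$, and hence $\vartheta Q_{ij}$, by $\max(S^{O(1)},p^{-r_1}|Q_{ij}|)$.

If $|Q_{ij}|\leq|Q_{i'j}|$ for some $i'>i$, we are done. Otherwise the pivot minor of $q_1\wedge\dots\wedge q_{i-1}\wedge q_j$ realizes the norm of this vector, and it is the numerator of $Q_{ij}$. Its outward slopes and its pole order at $1$ are $O(S)$. So it has $O(S)$ zeros on the circle. On the residue disc of $z_0$ the Weierstrass degree of $Q_{ij}$ thus lies between $1$ and $O(S)$. Hence $|Q_{ij}|\leq O(S)|\vartheta Q_{ij}|$, which completes the induction.

\emph{Step 2.} Between $t=0$ and $t_-=2\theta$ the norms of the $q_i$ grow by at most $p^{O(S\theta)}$, and the norm of their determinant changes by at most such a factor. By Proposition \ref{angle}, the matrices of the $\Pi_i$ in $q$ therefore have norm $\leq p^{O(S\theta)}$ at $t_-$. They are analytic on the disc around $\infty$. Hence
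\[|A_0+A_1|=\Big|\sum\mu^+_\tau(\epsilon_i)\Pi_i(\infty)\Big|\leq p^{-r_1/2}.\]

\emph{Step 3.} Let $v\in W$ have coordinates of norm $1$ and satisfy $A_1v=\epsilon_jv$. Then $|A_0v|\leq p^{-r_1/2}$. Put $Y=z-1$ and $H=1+\max_i(\lambda_i-\lambda_j)=O(S)$. Solve
\[Y\tfrac d{dY}v'+\big(A_1-\epsilon_j+\tfrac Y{1+Y}A_0\big)v'\equiv-\tfrac Y{1+Y}A_0v\pmod{Y^{H}}\]
for a polynomial $v'\in Y\,W[Y]$ of degree $<H$. The inverse of $Y\frac d{dY}$ has norm $\leq H$ on such polynomials. The matrix in brackets is triangular of norm $S^{O(1)}$, with diagonal of norm $\leq p^{-r_1}$. So $|v'|\leq S^{O(1)}p^{-r_1/2}$, and $\|v+v'\|=\|v\|$ near $t=0$.

Modulo $Y^H$, the section $v+v'$ lies in the $j$-th formal line. So it is a section of $Y^{-\lambda_j}M_x$. By Jensen's formula the two outward slopes of $\lg\|v\|$ at $t=0$ have sum at least $-\lambda_j$. This proves \eqref{lambda}.
\end{proof}

\subsection{The ramified case}
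Fix $\sigma|\tau$, and let $o$ be the point $t=0$ of the skeleton of $\Ubb_\tau$. Let $c_0>0$ be smaller than all distances between branch points of the tree spanned by $0$, $\infty$ and the marked points. Let $\mathscr T$ be the union of
\begin{itemize}
\item the path $[z_\sigma,o]$ and the segment $-\theta_0/2\leq t\leq3\theta_0$ of the skeleton;
\item one side segment for each direction that leaves this path towards another marked point, of length $\theta_0/2$ if it starts at $o$ and of length $c_0/2$ otherwise.
\end{itemize}

We define a piecewise linear function $\chi\geq0$ on $\mathscr T$ with rational slopes. It equals $\theta_0$ near $z_\sigma$. On each side segment, and on $[-\theta_0/2,0]$, it decreases linearly to $0$ at the free end. Along the path and then up to $t=2\theta_0$ it is continued so as to be harmonic. From there it decreases linearly to $0$ at $t=3\theta_0$. We extend $\chi$ by retraction. Then
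\[\chi\leq C\theta_0\ \text{ everywhere},\qquad\chi\geq\theta_0/2\ \text{ on $[z_\sigma,o]$ and on the segment $|t|\leq\theta_0/4$},\]
and $\Delta\chi$ is a finite sum of point masses which are positive except at $t=2\theta_0$.

\begin{prop}\label{sweep}
Let $x$ be near of depth $r_1$, with $|\beta|=|\beta_0|$ and $|\nu(x)-\nu^*|\leq\eta S/2$. Then $\Delta\Psi^\circ_k$ has mass $\leq C\eta S$ on $\{\chi>0\}$.
\end{prop}
\begin{proof}
Put $\xi=(z-z_\sigma)/(z-z_{\sigma'})$, $\partial=\xi\frac d{d\xi}$, $Y=\xi-1$ and $\varrho=\varrho(\beta)$. The circle $t=\theta_0$ is $|Y|=\varrho$. Let $\beta'\in(c_i-c_j)\beta+\Z$ with $i\neq j$. We first observe:
\begin{quote}
$(*)$ For the Gauss norm of a radius $\varrho'\in(\varrho,1)$, the operator $\partial+\beta'$ is invertible on $\{\sum_{m\geq0}h_mY^m\}$ and on $\{\sum_{m<0}h_mY^m\}$, with inverse of norm $O(1+1/\lg(\varrho'/\varrho))$.
\end{quote}
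Indeed, it sends $(h_m)$ to $((m+\beta')h_m+(m+1)h_{m+1})$. Solving for $h_m$ in terms of higher coefficients produces quotients of a product of $j$ consecutive integers by a product of $j+1$ consecutive numbers $m+\beta'$. As $\val(\beta)\notin\Z$, these quotients are $O((j+1)\varrho^j)$.

For a triangular basis $q$ let ${\rm def}(q)=\sum\lg\|q_i\|-\lg\|q_1\wedge\dots\wedge q_d\|$, and put
\[\Upsilon=\lg\|q_1\wedge\dots\wedge q_k\|+\lg\|q_{k+1}\wedge\dots\wedge q_d\|-\lg\|q_1\wedge\dots\wedge q_d\|.\]
Then $0\leq\Upsilon\leq{\rm def}(q)$ and $\Delta\Psi^\circ_k\leq\Delta\Upsilon+\Delta\Psi^\circ_d$. By \eqref{circ}, the mass of $\Delta\Psi_k^\circ$ on a region is thus bounded, up to $O(r_1)$, by the sum of the outward slopes of $\Upsilon$ at its boundary. If ${\rm def}(q)=O(\lg S)$ on a collar of width $\theta/2$ beyond a boundary point, then by convexity the slope there is at most $O(\theta^{-1}\lg S+r_1)=o(S)$.

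\emph{Step 1: the part $t\leq\theta_0-\theta$.} Let $V$ be the annulus $-\frac34\theta_0\leq t\leq\theta_0-\theta/2$ with one open disc removed for each side segment. This disc contains the marked points in that direction, and its distance from the path is $\frac32$ times the length of the segment.

In the coordinate $\xi$, the affinoid $V$ is a closed disc around $0$ minus discs $|\xi/\xi_j-1|<\varrho_j<1$. Here we use that $z_{\sigma'}$ is closest to $z_\sigma$. The number $-\lg\varrho_j$ is the distance of the disc from the path $[z_\sigma,z_{\sigma'}]$, so $\varrho_j\geq p^{\theta/2}\varrho$. By the Mittag-Leffler decomposition and $(*)$, the operator $\partial+\beta'$ is invertible on $\Ocal(V)$ and on the circles of the boundary collars, with inverse of norm $O(\theta^{-1})$.

On $V$ the graded pieces of $M_x$ have generators on which $\partial$ acts by $c_i\beta+\lambda_{i,\sigma}+O(p^{-r_1})$. So they lift to a basis of eigenvectors over $V$. By Lemma \ref{wronski} its defect is $O(\lg S)$ on the collars. Hence the mass on $\{\chi>0,\ t\leq\theta_0-\theta\}$ is $o(S)$.

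\emph{Step 2: the part $\theta_0-\theta\leq t\leq3\theta_0$.} Consider the extension of $M_x$ over the disc $t\geq\theta_0-2\theta$ around $\infty$, that is $|Y|\leq p^{2\theta}\varrho$. Write $\mu^+_i=\mu^+_\tau(\epsilon_i)$. Then $\partial g_i=\omega_ig_i$, where $\omega_i$ is $c_i\beta-\mu^+_i/Y$ plus an analytic function of norm $O(p^{-r_1})$. By $(*)$ for power series, the $g_i$ lift to a basis $q$ on this disc with
\[\partial q_j=\omega_jq_j+Y^{-1}\sum\nolimits_{i<j}C_{ij}q_i,\qquad C_{ij}\in L .\]
On $|t-\theta_0|\leq2\theta$ the quotient norms of the $g_i$ vary by at most a factor $p^{O(S\theta)}$. We scale the $g_i$ so that these norms are $1$ up to such a factor. We claim that $|C_{ij}|\leq p^{-r_1+O(S\theta)}$.

On $\theta_0-2\theta\leq t\leq\theta_0-\theta$ the $g_i$ lift to eigenvectors $f'_i$ with defect $O(\lg S)$, as in Step 1. Write $q_j=\sum h_{ij}f'_i$ with $h_{jj}=1$. Then
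\begin{equation}\label{inner}
(\partial+\omega_i-\omega_j)h_{ij}=Y^{-1}\sum\nolimits_{i\leq i'<j}h_{ii'}C_{i'j}.
\end{equation}
At $\infty$ write $q_j=\sum k_{ij}f_i$ with $k_{jj}=1$. Comparing residues gives
\begin{equation}\label{outer}
C_{ij}=(\mu^+_j-\mu^+_i)k_{ij}-\sum\nolimits_{i<i'<j}k_{ii'}C_{i'j}.
\end{equation}
We prove the claim, together with $|h_{ij}|\leq p^{-r_1+O(S\theta)}$ and $|k_{ij}|\leq p^{O(S\theta)}$ for $i<j$, by induction on $j-i$. By \eqref{inner} and $(*)$, the norm of $q_j$ modulo $q_1,\dots,q_{i-1}$ at $t=\theta_0-\theta$ is at most $p^{O(S\theta)}\max(1,|C_{ij}|)$. By \eqref{slow} for $q_1\wedge\dots\wedge q_{i-1}\wedge q_j$, the same holds at $t_-$. Proposition \ref{angle} and the maximum principle on the disc $t\geq t_-$ now give
\[|k_{ij}|\leq p^{O(S\theta)}\max(1,|C_{ij}|).\]
So \eqref{outer} yields $|C_{ij}|\leq p^{-r_1+O(S\theta)}\max(1,|C_{ij}|)$, which proves the claim since $S\theta\ll r_1$. The other two bounds follow.

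Thus ${\rm def}(q)={\rm def}(f')=O(\lg S)$ on the inner collar. At $t=3\theta_0$ the outward slope of $\Upsilon$ is $\leq C\eta S$. This follows from \eqref{slow}, as the determinant term has slope $\sum_i\nu_{i,\tau}/N+O(r_1)$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound} for ramified $K$]
At $x_1$ we have $\beta=0$. So the mass of $\Delta\Psi^\circ_k$ on the annulus $|t|\leq\theta_0/4$ of $\Ubb_{\tau+1}$ is $n_{k,\tau+1}-n_{k,\tau}/p+o(S)$. By \eqref{slope} these masses add up to $s_k/\val(\pi)+o(S)$. Each point of these annuli retracts, in one of the trees $\mathscr T$, to $[z_\sigma,o]$ or to the segment $|t|\leq\theta_0/4$. Hence we can choose $k$ and $\sigma$ such that
\[\mathscr J(x)=\int\chi\,\Delta\Psi^\circ_k=\int\Psi^\circ_k\,\Delta\chi\]
satisfies $\mathscr J(x_1)\geq c\,\theta_0S$, with $c>0$ depending only on $K$ and $d$.

By \eqref{circ}, $\mathscr J$ is up to $O(r_1)$ a positive rational combination of differences $\Psi_k(\zeta)-\Psi_k(2\theta_0)$. Let $\Bbf$ be the disc $|\beta|\leq|\beta_0|$, with $\epsilon=\epsilon(x_1)$. Form the corresponding product of powers of the functions in Lemma \ref{functions} (b), and apply Lemma \ref{max}. We obtain a point $x'$ as in Proposition \ref{sweep} with $\mathscr J(x_1)\leq\mathscr J(x')+O(r_1)$. Thus
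\[c\,\theta_0S\leq C\eta\,\theta_0S+O(r_1),\]
which is false for $\eta$ small and $S$ large.
\end{proof}

\subsection{Finiteness of the number of components}
\begin{proof}[Proof of Theorem \ref{main}]
The space $\Wcal^d$ is a finite disjoint union of open polydiscs, indexed by the characters of the torsion subgroup of $(\Ocal_K^\times)^d$. Each of them contains an algebraic character $\lambda^\circ$. By Lemma \ref{fredholm} (ii), applied to large closed polydiscs, every irreducible component of $X$ has a point over one of the finitely many resulting affinoids $\Bbf_*$. By Theorem \ref{bound} it meets the locus $s\leq S_{\max}$ over $\Bbf_*$. This locus is affinoid by Theorem \ref{finite}, so it meets only finitely many irreducible components.
\end{proof}

\begin{proof}[Proof of Corollary \ref{question}]
After enlarging $\mathbb F$, let $\bar\rho$ be the semisimple representation with trace $\bar\tau$. A nonempty Zariski open subset of an irreducible rigid space is connected. So the smooth space $U$ has finitely many connected components. The same holds for the space $\Scal^\square(\bar\rho)$ of framed lifts with a rigidified regular triangulation, which is a $\Gm^d$-torsor over $U$ by \cite[proof of Th\'eor\`eme 2.6]{BHS}. It therefore holds for the Zariski open subspace on which the triangulation is nowhere split.

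This subspace maps onto the rigid points of $\Scal^{\rm ns}(\bar\tau)$, because after extension of scalars every representation has a lattice with semisimple reduction. So $\Scal^{\rm ns}(\bar\tau)$ has finitely many connected components. They are smooth, hence irreducible, and $X(\bar\tau)$ is the union of the closures of their images.
\end{proof}

\end{document}
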